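\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theon}{Theorem}
\renewcommand{\thetheon}{\Alph{theon}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{exem}[theo]{Example}

\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}\ }
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fr}{\mathfrak r}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Mm}{\mathcal M}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Xx}{\mathcal X}
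\newcommand{\be}{\mathbf e}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mat}{\mathrm M}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\tr}{tr}

\title[Blocks of classical groups over finite rings]
{Blocks modulo $\ell$ of linear and classical groups over finite rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be the unit group of a finite ring of $p$-power order or, for $p$ odd,
the unitary group of such a ring with involution. Examples are
$\GL_n(\ZZ/p^r)$, $\Sp_{2n}(\ZZ/p^r)$ and $\mathrm O_n(\ZZ/p^r)$.
We determine the group algebra of $G$ over $\overline\ZZ[1/p]$ up to Morita
equivalence. It is a product of group algebras of products of classical groups
over finite fields, and the factors, with their multiplicities, are computed
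from the centralizers of the elements of $G$. This expresses the blocks and the
decomposition matrix of $G$ at every prime $\ell\neq p$ in terms of those of
groups over finite fields.
\end{abstract}

\maketitle

\section*{Introduction}

\para{1}
Let $\Oo$ be a complete discrete valuation ring with finite residue field
$\FF_q$ of characteristic $p$, and let $\Oo_r$ be its quotient of length $r$.
The groups $\GL_n(\Oo_r)$, together with their symplectic, orthogonal and
unitary analogues, carry the smooth irreducible representations of the
corresponding compact groups over $\Oo$. Let $\ell$ be a prime other than $p$.
The problem considered here is to find the $\ell$-blocks of these groups up to
Morita equivalence, and their decomposition matrices. For $r=1$ this is the
modular theory of the finite classical groups. We show that, for all $n$ and
$r$, only blocks of products of such groups occur, and we determine how many
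times they occur. Outside the linear case we assume that $p$ is odd.

\para{2}
For $r\geqslant2$, earlier work deals mostly with complex representations and
with particular families of them. Singla \cite{Si1,Si2} treated the case $r=2$.
The regular representations were constructed by Krakovski, Onn and Singla
\cite{KOS} and by Stasinski and Stevens \cite{SS} for $\GL_n$, and by Shechter
\cite{Sh} for classical groups. The Jordan decomposition of Hill \cite{Hi}
(see also \cite{CMO,Ch}) reduces the study of $\GL_n(\Oo_r)$ to the
representations lying above nilpotent orbits, but does not describe those.

On the modular side, the reductions of Fong \cite{Fo} replace a block of any
finite group having a normal $p$-subgroup by a block of a twisted group algebra
of some subquotient. They do not say which subquotients arise, whether the
twist is trivial, or how often each subquotient arises. We answer these three
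questions.

\para{3}
The proof requires a wider class of groups. Let $A$ be a finite ring of
$p$-power order. In the \emph{linear case} we put $G(A)=A^\times$. In the
\emph{unitary case}, $p$ is odd, $A$ is endowed with an involution $*$, and
$G(A)=\{g\in A\mid g^*g=1\}$. For a semisimple ring $R$, the group $G(R)$ is a
product of general linear groups over finite fields in the first case, and of
general linear, unitary, symplectic and orthogonal groups over finite fields in
the second. Put $\Lambda=\overline\ZZ[1/p]$, where $\overline\ZZ\subset\CC$ is
the ring of algebraic integers.

\begin{theon}\label{ThA}
There are semisimple subquotients $R_1,\dots,R_s$ of $A$ and integers
$d_i\geqslant1$ such that
\[
\Lambda[G(A)]\simeq\prod_{i=1}^s\Mat_{d_i}\bigl(\Lambda[G(R_i)]\bigr).
\]
For every prime $\ell\neq p$, the decomposition matrix of $G(A)$ is the direct
sum of those of the groups $G(R_i)$.
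\end{theon}

The resulting equivalences between $\ell$-blocks preserve defect groups and
fusion systems. In the linear case, it follows that the decomposition numbers
of $G(A)$ are governed by $q$-Schur algebras, through the work of Dipper and
James \cite{DJ}, and that Brou\'e's abelian defect group conjecture holds for
the $\ell$-blocks of $G(A)$ (Corollary \ref{broue}).

\para{4}
The $R_i$ come out of a recursive construction which involves choices. Our main
result computes them without any representation theory. Let $\Mm$ be the free
abelian group on the isomorphism classes $[R]$ of semisimple rings (with
involution, in the unitary case). For $g\in G(A)$, let $A^g$ be the centralizer
of $g$ in $A$ and $\overline{A^g}$ the quotient of $A^g$ by its radical. Put
\begin{equation*}
\Phi(A)=\sum_{g}\bigl[\,\overline{A^g}\,\bigr]\in\Mm,
\end{equation*}
where $g$ runs over representatives of the conjugacy classes of $G(A)$.

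\begin{theon}\label{ThB}
Up to order and isomorphism, there is exactly one family of semisimple rings
$R_1,\dots,R_s$ such that
\[
\Phi(A)=\Phi(R_1)+\dots+\Phi(R_s).
\]
Theorem \ref{ThA} holds for this family. In particular $\Phi(A)$ determines
$\Lambda[G(A)]$ up to Morita equivalence.
\end{theon}

\para{5}
This equation is triangular, and for general linear groups it has a closed
solution. Let $\fo$ be a finite commutative local ring with residue field
$\FF_q$, for instance $\Oo_r$. Call $g\in\GL_d(\fo)$ \emph{indecomposable} if
it is not conjugate to a block diagonal matrix with two blocks. Its centralizer
in $\Mat_d(\fo)$ is then a local ring. Let $a(d,f)$ be the number of
indecomposable classes in $\GL_d(\fo)$ for which this ring has residue field
$\FF_{q^f}$. Let $\nu(Q,j)$ be the number of monic irreducible polynomials of
degree $j$ over $\FF_Q$ with non-zero constant term. Define $c(d,f)$, by
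induction on $d$, by
\begin{equation}\label{defc}
a(d,f)=\sum_{\varphi j=f}\ \sum_{\delta j\mid d}
c(\delta,\varphi)\,\nu(q^{\varphi},j).
\end{equation}

\begin{theon}\label{ThC}
The $c(d,f)$ are non-negative integers. Let $\Xx$ be a set with a map
$x\mapsto(d(x),f(x))$ whose fibre above $(d,f)$ has $c(d,f)$ elements. Then
$\Lambda[\GL_n(\fo)]$ is Morita equivalent to
\[
\prod_{m}\Lambda\Bigl[\,\prod_{x\in\Xx}\GL_{m(x)}(\FF_{q^{f(x)}})\Bigr],
\]
where $m$ runs over the maps $\Xx\to\ZZ_{\geqslant0}$ such that
$\sum_x m(x)d(x)=n$.
\end{theon}

\para{6}
In Section \ref{SecTypes} we climb up the radical of $A$ by Clifford theory,
using only characters that satisfy $\chi(1+by)=\chi(1+yb)$. This is the
relation appearing in Vaserstein's description of relative $K_1$ \cite{Va}, and
the identities we use for it are those of the Dennis--Stein symbols \cite{DS}.
They force every stabilizer met on the way to be the group of a subring. For the
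$p$-groups attached to nilpotent algebras, the closest earlier results are the
proofs of Gutkin's conjecture by Halasi \cite{Ha} and Boyarchenko \cite{Bo},
and Andr\'e's version with involution \cite{An}. Our Lemma \ref{pairing} is a
counterpart of Boyarchenko's commutator pairing. Heisenberg representations are
extended by first extending them to a maximal unipotent subgroup, as Bushnell
and Kutzko do for $\beta$-extensions \cite[\S5.2]{BK}.

In Section \ref{SecAlg} we pass to coefficients in $\Lambda$. We need there an
integral form of the equivalence $\sigma\mapsto\kappa\otimes\sigma$ given by
M\'\i nguez and S\'echerre \cite[\S2.4]{MS} over fields of characteristic other
than $p$. In Section \ref{SecMult} we show that the construction is compatible
with passing to the centralizer of a separable subring. Theorems \ref{ThB} and
\ref{ThC} follow by counting.

\para{7}
Three things are not done here. The unitary case with $p=2$ is not treated.
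Decomposition numbers of groups over finite fields are taken as given, although
they are not all known. Finally, the multiplicities are expressed through
numbers of conjugacy classes, and we do not classify these classes.

\section*{Notation and conventions}

\para{1}
Apart from group algebras, coefficient rings and $\Mm$, all rings below are
finite, unital and of $p$-power order. Subrings contain the unit. The radical of
$B$ is $\fr(B)$, and $\overline B=B/\fr(B)$. We fix $A$, and an integer
$N\geqslant1$ such that $p^NA=0$. All the finite rings we meet are killed by
$p^N$.

\para{2}
The two cases are treated together. In the unitary case, $p$ is odd and each
ring has an involution $*$, that is, an anti-automorphism whose square is the
identity. \emph{Subrings and ideals are then stable under $*$, and
homomorphisms commute with $*$, unless the contrary is stated.} We put
$\tau(g)=(g^*)^{-1}$ for a unit $g$. In the linear case $\tau$ is the identity,
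and every mention of $*$ is to be ignored. Ideals are two-sided. For an ideal
$\fa\subseteq\fr(B)$ we put
\[
G(B)=(B^\times)^\tau,\qquad U(\fa)=(1+\fa)^\tau,
\]
where the exponent denotes fixed points.

\para{3}
Representations are complex unless other coefficients are named. The set of
classes of irreducible representations of a finite group $H$ is $\Irr(H)$.
A character is a homomorphism to $\CC^\times$. The group of characters of a
finite abelian group $V$ is $V^\vee$. If $V$ is a bimodule, so is $V^\vee$,
with $(b\phi b')(y)=\phi(b'yb)$.

\section{Preliminaries}

\para{1.1}
We use Glauberman's lemma \cite[13.8, 13.9]{Is} in the following form. Let a
group of order $2$ act on a finite $p$-group $P$, with $p$ odd, and compatibly
on a non-empty set on which $P$ is transitive. Then the fixed points of this set
form one non-empty orbit under the group of fixed points of $P$.

In particular, a surjective $\tau$-equivariant group homomorphism whose kernel
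is a $p$-group is surjective on fixed points. For example
$G(B)/U(\fa)=G(B/\fa)$. We use this without further comment.

An abelian $p$-group $Q$ on which $\tau$ acts is the product of $Q^\tau$ and of
the subgroup of all $x\tau(x)^{-1}$. Restriction therefore identifies the
$\tau$-invariant characters of $Q$ with the characters of $Q^\tau$. For the same
reason, a non-degenerate $\tau$-invariant pairing on $Q$ is non-degenerate on
$Q^\tau$.

\para{1.2}
Let $P$ be a normal $p$-subgroup of a finite group $H$, and let
$\eta\in\Irr(P)$ be invariant under $H$. If $\eta$ extends to a Sylow
$p$-subgroup of $H$, it extends to $H$ \cite[8.16, 11.31]{Is}. If $\kappa$ is
an extension of $\eta$ to $H$, then $\sigma\mapsto\kappa\otimes\sigma$ is a
bijection from $\Irr(H/P)$ to the set of irreducible representations of $H$
containing $\eta$ \cite[6.17]{Is}.

\para{1.3}
For a semisimple ring $R=\prod_k\Mat_{m_k}(\FF_{q_k})$, put
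\[
\widetilde R=\prod_k\Mat_{m_k}(W_N(\FF_{q_k})),
\]
where $W_N$ denotes Witt vectors of length $N$. Thus
$\widetilde R/p\widetilde R=R$. The ring $S=\widetilde R$ is free and separable
over $\ZZ/p^N$, so its Hochschild cohomology vanishes in positive degrees
(see \cite{DI}). Disregarding involutions for the moment, this has the
following standard consequences.
\begin{enumerate}
\item[(S1)] The functor $M\mapsto M^S=\{m\in M\mid sm=ms\text{ for all }s\in S\}$
is exact on $S$-bimodules.
\item[(S2)] Every derivation from $S$ to an $S$-bimodule is inner.
\item[(S3)] Every ring homomorphism $S\to\overline B$ lifts to $B$, and its
lifts form one orbit under conjugation by $1+\fr(B)$.
\end{enumerate}

In the unitary case, (S3) shows that the anti-homomorphisms $S\to S$ lifting the
involution of $R$ are odd in number. They are bijective, because they are so
modulo $p$, and inversion permutes them. One of them is therefore an involution,
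with which we endow $S$. Applying 1.1 to the action
$\rho\mapsto*\circ\rho\circ*$ on the lifts in (S3), we get the following lemma
in both cases.

\begin{lemm}\label{lift}
Every homomorphism $\widetilde R\to\overline B$ lifts to $B$, and two lifts are
conjugate under $U(\fr(B))$. Reduction thus gives a bijection
\[
\Hom(\widetilde R,B)/G(B)\longrightarrow\Hom(R,\overline B)/G(\overline B).
\]
\end{lemm}

\para{1.4}
In the unitary case, a semisimple ring is a product of factors of two kinds:
rings $\Mat_m(\FF_Q)\times\Mat_m(\FF_Q)^{\rm op}$ with the exchange involution,
and rings $\Mat_m(\FF_Q)$ with the adjoint involution of a non-degenerate
symmetric, alternating or hermitian form. Such a form has a non-degenerate
subspace of dimension $1$ or $2$.

In both cases, $R$ thus contains an idempotent fixed by $*$ whose rank in each
simple factor is prime to $p$. By Lemma \ref{lift}, applied to
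$\FF_p\times\FF_p$, it lifts to an idempotent $\varepsilon=\varepsilon^*$ of
$S=\widetilde R$. We fix one such $\varepsilon$ for each $R$.

\begin{lemm}\label{dual}
Let $M$ be a finite $S$-bimodule. The map that sends $\phi$ to the character
$m\mapsto\phi(\varepsilon m)$ is an isomorphism $(M^\vee)^S\to(M^S)^\vee$.
\end{lemm}

\begin{proof}
The group $(M^\vee)^S$ is dual to $M/[S,M]$. We must therefore show that
$m\mapsto\varepsilon m$ induces an isomorphism $M^S\to M/[S,M]$. Cutting $M$ by
the central idempotents of $S$, we may assume that $S=\Mat_n(W)$ with
$W=W_N(\FF_Q)$. Then $M=\Mat_n(M_0)$ for a $W$-bimodule $M_0$. The group $M^S$
consists of the scalar matrices with entry in $M_0^W$, and the trace identifies
$M/[S,M]$ with $M_0/[W,M_0]$. Since $W$ is a direct factor of the ring
$W\otimes W$, we have $M_0=M_0^W\oplus[W,M_0]$. With these identifications, our
map is multiplication by $\tr(\varepsilon)$. This is the rank of $\varepsilon$,
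which is prime to $p$.
\end{proof}

\para{1.5}
Call \emph{frame} of $B$ a sequence $e_1,\dots,e_t$ of orthogonal idempotents,
possibly zero, with sum $1$ and with $e_i^*=e_{t+1-i}$. It defines
\[
\fn(B)=\bigoplus_{i<j}e_iBe_j,\qquad \fm(B)=\bigoplus_i e_iBe_i .
\]
Both are stable under $*$, and $1+\fn(B)$ is a $p$-group normalized by
$\fm(B)^\times$.

\begin{lemm}\label{sylow}
Every ring $B$ has a frame such that $(1+\fn(B))^\tau$ maps onto a Sylow
$p$-subgroup of $G(\overline B)$.
\end{lemm}

\begin{proof}
A frame is a homomorphism from $(\ZZ/p^N)^t$, with the involution that reverses
the factors. By Lemma \ref{lift} and 1.1, we may assume that $B$ is semisimple.
Inserting zero idempotents, we may treat each factor separately.

For a general linear group, use the projections attached to a basis, in the
reverse order on the opposite ring if there is one. For the group of a form, use
the projections attached to a Witt decomposition into isotropic lines and an
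anisotropic kernel, the latter being placed in the middle. In each case
$(1+\fn(B))^\tau$ is the unipotent radical of a Borel subgroup.
\end{proof}

\section{Trace characters and types}\label{SecTypes}

In this section we construct the pairs from which the representations of $G(A)$
are induced. The construction enlarges an ideal one layer at a time. A minimal
layer is either isotropic (\S\ref{ParIso}) or non-degenerate (\S\ref{ParHeis}),
and each case leads to a smaller problem of the same kind. The two steps are
stated for layers that need not be minimal, as this is required in Section
\ref{SecMult}.

\subsection{Trace characters}

\begin{defi}
A \emph{triple} $(B,\fa,\chi)$ consists of a ring $B$, an ideal
$\fa\subseteq\fr(B)$ and a $\tau$-invariant character $\chi$ of $1+\fa$ such
that
\begin{equation}\label{trace}
\chi(1+by)=\chi(1+yb),\qquad b\in B,\ y\in\fa .
\end{equation}
\end{defi}

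Note that $\chi$ is defined on the whole of $1+\fa$, even in the unitary case.
Applying \eqref{trace} to a unit $b$ and to $yb^{-1}$, we see that $\chi$ is
invariant under $B^\times$. For a group $H$ between $U(\fa)$ and $G(B)$, we
write $\Irr(H|\chi)$ for the set of irreducible representations of $H$ on which
$U(\fa)$ acts through $\chi$.

\begin{lemm}\label{trivial}
For any frame of $B$, the character $\chi$ is trivial on $1+(\fa\cap\fn(B))$.
\end{lemm}

\begin{proof}
This group is generated by the elements $1+y$ with $y\in e_i\fa e_j$ and $i<j$.
For these we have $\chi(1+y)=\chi(1+e_iy)=\chi(1+ye_i)=1$.
\end{proof}

\begin{prop}\label{terminal}
If $\fa=\fr(B)$, the restriction of $\chi$ to $U(\fa)$ extends to a character
$\kappa$ of $G(B)$, and $\sigma\mapsto\kappa\otimes\sigma$ is a bijection from
$\Irr(G(\overline B))$ to $\Irr(G(B)|\chi)$.
\end{prop}

\begin{proof}
Take a frame as in Lemma \ref{sylow}. By Lemma \ref{trivial}, $\chi$ extends to
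a character of the Sylow $p$-subgroup $(1+\fn(B))^\tau U(\fa)$ that is trivial
on $(1+\fn(B))^\tau$. Now apply 1.2.
\end{proof}

\subsection{The pairing attached to a layer}

Fix a triple $(B,\fa,\chi)$ and write $\fr=\fr(B)$. A \emph{layer} is an ideal
$\fb$ such that
\[
\fa\subseteq\fb\subseteq\fr,\qquad \fr\fb+\fb\fr\subseteq\fa .
\]
We put $V=\fb/\fa$ and identify it with $(1+\fb)/(1+\fa)$. For $x\in\fr$ and
$y\in\fb$, put
\[
\langle x,y\rangle=\chi(1+xy)\,\chi(1+yx)^{-1}.
\]

\begin{lemm}\label{pairing}
\begin{enumerate}
\item This is a bi-additive pairing $\fr/\fa\times V\to\CC^\times$.
\item We have $\langle bxb',y\rangle=\langle x,b'yb\rangle$ for $b,b'\in B$,
and $\langle x^*,y^*\rangle=\langle x,y\rangle$.
\item The element $(1+y)^{-1}(1+x)(1+y)(1+x)^{-1}$ lies in $1+\fa$, and $\chi$
takes the value $\langle x,y\rangle$ on it.
\end{enumerate}
\end{lemm}

\begin{proof}
Put $x''=x+(1+xy)x'$. Then $(1+xy)(1+x'y)=1+x''y$ and $(1+yx)(1+yx')=1+yx''$.
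Together with the symmetric computation, this gives
\begin{equation}\label{DS}
\begin{split}
\langle x,y\rangle\langle x',y\rangle&=\langle x+(1+xy)x',\,y\rangle,\\
\langle x,y\rangle\langle x,y'\rangle&=\langle x,\,y+(1+yx)y'\rangle .
\end{split}
\end{equation}
By \eqref{trace}, the symbol is $1$ when one of its arguments lies in $\fa$.
Letting $x'$ and $y'$ run over $\fa$ in \eqref{DS}, we see that the symbol
depends only on its arguments modulo $\fa$. In general $xyx'$ and $yxy'$ lie in
$\fa$, so \eqref{DS} gives (1).

Since $xy$ and $yx$ lie in $\fa$, relation \eqref{trace} gives
$\chi(1+bxy)=\chi(1+xyb)$ and $\chi(1+yxb')=\chi(1+b'yx)$. Hence
$\langle bx,y\rangle=\langle x,yb\rangle$ and
$\langle xb',y\rangle=\langle x,b'y\rangle$. The second formula of (2) follows
from $\chi(g^*)=\chi(g)^{-1}$.

For (3), put $y_1=y(1+x)^{-1}$ and $x_1=(1+y_1)^{-1}x$. We have
\[
(1+y_1)(1+x_1y_1)=(1+x)(1+y)(1+x)^{-1},\qquad (1+y_1)(1+y_1x_1)=1+y .
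\]
The element in question is thus $(1+y_1x_1)^{-1}(1+x_1y_1)$, on which $\chi$
takes the value $\langle x_1,y_1\rangle$. As $x_1\equiv x$ and $y_1\equiv y$
modulo $\fa$, this value is $\langle x,y\rangle$.
\end{proof}

The layer is \emph{isotropic} if the pairing is trivial on $V\times V$, and
\emph{non-degenerate} if it is non-degenerate on $V\times V$. By Lemma
\ref{pairing}, the set
\begin{equation}\label{defcc}
\fc=\{x\in\fr\mid\langle x,y\rangle=1\text{ for all }y\in\fb\}
\end{equation}
is an ideal of $B$. It contains $\fa$, and it contains $p$ because $p$ is
central.

\begin{lemm}\label{dicho}
If $\fa\neq\fr$, there is a layer $\fb\neq\fa$ that is isotropic or
non-degenerate.
\end{lemm}

\begin{proof}
Let $\fb$ be minimal among the ideals with $\fa\subsetneq\fb\subseteq\fr$. The
ideal $\fa+\fr\fb+\fb\fr$ differs from $\fb$ since $\fr$ is nilpotent, so it
equals $\fa$. Thus $\fb$ is a layer. By minimality again, $\fc\cap\fb$ is
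either $\fb$ or $\fa$.
\end{proof}

\subsection{Isotropic layers}\label{ParIso}

Let $\fb$ be an isotropic layer. By Lemma \ref{pairing}(3), the group
$Q=(1+\fb)/\Ker\chi$ is abelian. The characters $\psi$ of $1+\fb$ that extend
$\chi$ therefore form a torsor under $V^\vee$. For such a $\psi$, put
\[
D_\psi(b,y)=\psi(1+by)\,\psi(1+yb)^{-1},\qquad b\in B,\ y\in\fb .
\]

\begin{lemm}\label{deriv}
The map $d_\psi:b\mapsto D_\psi(b,\cdot)$ is a derivation from $B$ to $V^\vee$
that vanishes on $\fb$. For $\phi\in V^\vee$ we have
\begin{equation}\label{twist}
D_{\psi\phi}(b,y)=D_\psi(b,y)\,\phi(by-yb),\qquad
D_{\psi\circ\tau}(b,y)=D_\psi(b^*,y^*).
\end{equation}
\end{lemm}

\begin{proof}
The identities \eqref{DS} hold for $D_\psi$, with $x,x'\in B$, by the same
computation. We have $D_\psi(b,y)=1$ for $y\in\fa$ by \eqref{trace}, and for
$b\in\fb$ by isotropy. As before, $D_\psi$ factors through $B/\fb\times V$. It is
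bi-additive because $xyx'\in\fb$ and $yxy'\in\fa$. Inserting the factor
$\psi(1+b'yb)$ and its inverse, we find
\[
D_\psi(bb',y)=D_\psi(b,b'y)\,D_\psi(b',yb),
\]
which is the Leibniz rule. Formulas \eqref{twist} follow from the definition.
\end{proof}

Let $\Omega$ be the set of $\tau$-invariant extensions $\psi$. For
$\psi\in\Omega$, the kernel $B_\psi$ of $d_\psi$ is a subring containing $\fb$,
and $(B_\psi,\fb,\psi)$ is a triple.

\begin{prop}\label{iso}
The stabilizer of $\psi\in\Omega$ in $G(B)$ is $G(B_\psi)$, and induction gives
a bijection
\[
\coprod_{\psi\in\Omega/G(B)}\Irr(G(B_\psi)|\psi)\longrightarrow\Irr(G(B)|\chi).
\]
\end{prop}

\begin{proof}
For a unit $u$ we have $\psi(1+uyu^{-1})\psi(1+y)^{-1}=D_\psi(u,yu^{-1})$. So
$u$ fixes $\psi$ if and only if $u\in B_\psi$, in which case $u$ is a unit of
$B_\psi$ since it has finite order.

The image of $U(\fb)$ in $Q$ is $Q^\tau$. The image of $U(\fa)$ is the whole of
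$(1+\fa)/\Ker\chi$, because $\tau$ acts trivially on this group. By 1.1,
restriction is therefore a bijection $\Omega\to\Irr(U(\fb)|\chi)$. It commutes
with $G(B)$, and the proposition is now the Clifford correspondence for the
normal subgroup $U(\fb)$.
\end{proof}

\subsection{Non-degenerate layers}\label{ParHeis}

Let $\fb$ be a non-degenerate layer. A \emph{complement} to $\fb$ is a subring
$C$ such that
\[
C+\fb=B,\qquad C\cap\fb=\fa,\qquad \fr(C)\subseteq\fc .
\]
For a complement, $(C,\fa,\chi)$ is a triple and $\overline C=\overline B$.
Moreover $G(B)=G(C)U(\fb)$ and $G(C)\cap U(\fb)=U(\fa)$.

\begin{lemm}\label{compl}
A complement exists.
\end{lemm}

\begin{proof}
By non-degeneracy, $\fc\cap\fb=\fa$ and $\fc+\fb=\fr$. Put $R=\overline B$, and
let $\rho:\widetilde R\to B$ lift the projection $\widetilde R\to R$ (Lemma
\ref{lift}). Then $\rho(\widetilde R)\cap\fr=p\rho(\widetilde R)\subseteq\fc$.
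The subring $C=\rho(\widetilde R)+\fc$ thus maps onto $\overline B$ with kernel
$\fc$, and it is a complement.
\end{proof}

Fix a complement $C$. Let $\Hh$ and $Z$ be the quotients of $U(\fb)$ and
$U(\fa)$ by $U(\fa)\cap\Ker\chi$. Then $Z$ is central in $\Hh$, and
$\Hh/Z=V^\tau$. By Lemma \ref{pairing} and 1.1, the commutator pairing is
non-degenerate on $V^\tau$. So $\Irr(U(\fb)|\chi)$ has a single element $\eta$,
the Heisenberg representation of $\Hh$. It has dimension $|V^\tau|^{1/2}$ and its
trace vanishes outside $Z$. By Lemma \ref{pairing}(3), the group $U(\fr(C))$
centralizes $\Hh$. Conjugation thus defines an action of $G(\overline C)$ on
$\Hh$.

\begin{lemm}\label{weil}
The representation $\eta$ extends to a representation $\omega$ of
$G(\overline C)\ltimes\Hh$.
\end{lemm}

\begin{proof}
Take a frame of $C$ as in Lemma \ref{sylow}. It is also a frame of $B$. Let
$P\subseteq G(\overline C)$ be the image of $(1+\fn(C))^\tau$. By 1.2 it is
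enough to extend $\eta$ to $P\ltimes\Hh$.

Let $V_+$, $V_0$ and $V_-$ be the sums of the $e_iVe_j$ for $i<j$, $i=j$ and
$i>j$ respectively. They are stable under $\tau$. By Lemma \ref{pairing}(2),
$e_iVe_j$ pairs trivially with every such summand other than $e_jVe_i$. Hence
$V_0^\tau$ is non-degenerate and orthogonal to $V_\pm^\tau$, while $V_+^\tau$
and $V_-^\tau$ are isotropic and dual to each other.

Let $\Hh_+$ be the image in $\Hh$ of $(1+(\fb\cap\fn(B)))^\tau$. It meets $Z$
trivially by Lemma \ref{trivial}, so it maps isomorphically onto $V_+^\tau$.
Let $\Hh_0$ be the inverse image of $V_0^\tau$ in $\Hh$. It is generated by $Z$
and the image of $(1+(\fb\cap\fm(B)))^\tau$, and it centralizes $\Hh_+$. The
space $Y$ of vectors of $\eta$ fixed by $\Hh_+$ is stable under $\Hh_0$, and
\[
\dim Y=|V^\tau|^{1/2}\,|V_+^\tau|^{-1}=|V_0^\tau|^{1/2}.
\]
Thus $Y$ is the Heisenberg representation of $\Hh_0$. In particular it is
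irreducible.

Let $u\in(1+\fn(C))^\tau$. It normalizes $\Hh_+$. For
$x\in(1+(\fb\cap\fm(B)))^\tau$, the commutator $x^{-1}uxu^{-1}$ lies both in
$1+\fn(B)$ and in $U(\fb)$, so its image is in $\Hh_+$. Let $T$ be an operator
with $T\eta(h)T^{-1}=\eta(uhu^{-1})$ for all $h\in\Hh$. It follows that $T$
preserves $Y$ and commutes on $Y$ with $\Hh_0$. It is therefore scalar on $Y$.

There is thus a unique such $T=T_u$ which is the identity on $Y$. By uniqueness,
$T_u$ depends only on the image of $u$ in $P$, and $T_{uu'}=T_uT_{u'}$. This
defines the required extension.
\end{proof}

Let $H$ be a group between $U(\fa)$ and $G(C)$, and let $\pi$ be a
representation of $H$ on which $U(\fa)$ acts through $\chi$. The formula
\[
\pi^\sharp(cx)=\omega(\bar c)\eta(x)\otimes\pi(c),\qquad c\in H,\ x\in U(\fb),
\]
defines a representation of $H\ltimes U(\fb)$ that is trivial on the pairs
$(z,z^{-1})$ with $z\in U(\fa)$. It is therefore a representation of $HU(\fb)$.

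\begin{prop}\label{heis}
The map $\pi\mapsto\pi^\sharp$ is a bijection from $\Irr(H|\chi)$ to
$\Irr(HU(\fb)|\chi)$. The operation $\sharp$ commutes with restriction and with
induction between such groups $H$.
\end{prop}

\begin{proof}
By 1.2, the irreducible representations of $H\ltimes U(\fb)$ that contain $\eta$
are the $\omega\otimes\pi$ with $\pi\in\Irr(H)$, and they are pairwise distinct.
Such a representation factors through $HU(\fb)$ exactly when $U(\fa)$ acts on
$\pi$ through $\chi$. This gives the bijection. The assertion on restriction is
clear, and the one on induction is the projection formula.
\end{proof}

\subsection{Types}

\begin{theo}\label{types}
Let $(B,\fa,\chi)$ be a triple. There is a finite family of subrings
$B_i\supseteq\fa$ of $B$ and of representations $\kappa_i\in\Irr(G(B_i)|\chi)$
with the following properties.
\begin{enumerate}
\item The restriction of $\kappa_i$ to $U(\fr(B_i))$ is irreducible.
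\item The map $(i,\sigma)\mapsto\Ind_{G(B_i)}^{G(B)}(\kappa_i\otimes\sigma)$ is a
bijection from $\coprod_i\Irr(G(\overline B_i))$ to $\Irr(G(B)|\chi)$.
\end{enumerate}
\end{theo}

\begin{proof}
We use induction on $|B/\fa|$. If $\fa=\fr(B)$, take the single pair
$(B,\kappa)$ of Proposition \ref{terminal}. Otherwise choose a layer $\fb$ as in
Lemma \ref{dicho}.

If $\fb$ is isotropic, take the union of the families attached to the triples
$(B_\psi,\fb,\psi)$ for $\psi\in\Omega/G(B)$, and apply Proposition \ref{iso}.

If $\fb$ is non-degenerate, choose a complement $C$, and let $(C_i,\kappa'_i)$
be the family attached to $(C,\fa,\chi)$. Put $B_i=C_i+\fb$. Since
$B_i/\fb=C_i/\fa$, we have
\[
\overline B_i=\overline C_i,\qquad G(B_i)=G(C_i)U(\fb),\qquad
U(\fr(B_i))=U(\fr(C_i))U(\fb).
\]
By Proposition \ref{heis}, the representations $\kappa_i=(\kappa'_i)^\sharp$
have properties (1) and (2).
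\end{proof}

\section{The group algebra}\label{SecAlg}

In this section we prove Theorem \ref{ThA} and draw its consequences for blocks.
We fix the family $(B_i,\kappa_i)$ that the proof of Theorem \ref{types} attaches
to the triple $(A,0,1)$. We put
\[
G=G(A),\quad J_i=G(B_i),\quad J_i^1=U(\fr(B_i)),\quad R_i=\overline B_i,\quad
L_i=J_i/J_i^1=G(R_i).
\]
Let $\eta_i$ be the restriction of $\kappa_i$ to $J_i^1$, and let $\be_i$ be the
corresponding central idempotent of $\CC[J_i^1]$. It is fixed by $J_i$, and it
has coefficients in $\Lambda$ because $J_i^1$ is a $p$-group.

\subsection{Integral structure}

\begin{lemm}\label{unity}
The idempotents $g\be_ig^{-1}$, for all $i$ and all $g\in G/J_i$, are pairwise
orthogonal and their sum is $1$.
\end{lemm}

\begin{proof}
It is enough to check this in each irreducible representation $\pi$ of $G$.
Write $\pi=\bigoplus_{g\in G/J_i}gY$, where $Y$ is the space of
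$\kappa_i\otimes\sigma$. By 1.2, the representation $\be_j\pi$ of $J_j$ is a sum
of representations $\kappa_j\otimes\sigma'$. By Frobenius reciprocity and Theorem
\ref{types}, it is zero for $j\neq i$, and $\be_i\pi=Y$. The sum of the $gY$ with
$g\notin J_i$ is stable under $J_i$ and meets $Y$ trivially, so $\be_i$ kills
it. Hence $g\be_ig^{-1}$ acts on $\pi$ as the projection onto the summand $gY$.
\end{proof}

The next lemma is an integral form of the equivalence in \cite[\S2.4]{MS}.

\begin{lemm}\label{integral}
The representation $\kappa_i$ is realized on a free $\Lambda$-module $X_i$. The
map $\Lambda[J_i^1]\be_i\to\End_\Lambda(X_i)$ is bijective, and
$g\be_i\mapsto\kappa_i(g)\otimes\bar g$ defines an isomorphism
\[
\Lambda[J_i]\be_i\simeq\End_\Lambda(X_i)\otimes_\Lambda\Lambda[L_i].
\]
\end{lemm}

\begin{proof}
An irreducible representation of a $p$-group is monomial, so $\eta_i$ is realized
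on a free $\Lambda$-module $X_i$. The inverse of the isomorphism
$\CC[J_i^1]\be_i\to\End(X_i\otimes\CC)$ is
\[
T\longmapsto\frac{\dim\eta_i}{|J_i^1|}\sum_{x\in J_i^1}\tr(\eta_i(x^{-1})T)\,x .
\]
This formula proves the second assertion. For $T=\kappa_i(g)$, the traces that
occur are values of the character of $\kappa_i$, so they are algebraic integers.
Thus $\kappa_i(g)$ preserves $X_i$. The last map is a homomorphism of algebras
graded by $L_i$, and it sends $g\Lambda[J_i^1]\be_i$ bijectively onto
$\End_\Lambda(X_i)\otimes\bar g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThA}]
By Lemma \ref{unity}, the sum of the conjugates of $\be_i$ is a central
idempotent of $\Lambda[G]$, and $\be_i\Lambda[G]\be_i=\Lambda[J_i]\be_i$. So
$\Lambda[G]$ is the product of the algebras of matrices of size $(G:J_i)$ over
$\Lambda[J_i]\be_i$. Lemma \ref{integral} now gives the isomorphism, with
$d_i=(G:J_i)\dim\kappa_i$.

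For any commutative $\Lambda$-algebra $k$, the corresponding equivalence from
modules over $\prod_ik[L_i]$ to $k[G]$-modules is
\begin{equation}\label{equiv}
(\sigma_i)_i\longmapsto\bigoplus_i\Ind_{J_i}^G(X_i\otimes_\Lambda\sigma_i).
\end{equation}
It commutes with extension of scalars. Taking for $k$ the rings
$\overline\ZZ_\ell$, $\overline\QQ_\ell$ and $\overline\FF_\ell$, we obtain the
assertion on decomposition matrices.
\end{proof}

\begin{rema}
Let $G'$ be a normal subgroup of $G$ of index prime to $p$, for instance a
special orthogonal group. It contains all the conjugates of the $J_i^1$, so Lemma
\ref{unity} is a statement in $\Lambda[G']$. The same proof shows that
$\Lambda[G']$ is Morita equivalent to the product over $i$ of $(G:G'J_i)$ copies
of $\Lambda[(G'\cap J_i)/J_i^1]$.
\end{rema}

\subsection{Blocks modulo $\ell$}

Let $k$ be an algebraically closed field of characteristic $\ell\neq p$, made
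into a $\Lambda$-algebra. A Morita equivalence between two blocks over $k$ is
\emph{basic} if the bimodule that defines it has an endopermutation source. Such
an equivalence identifies defect groups and fusion systems \cite[\S7]{Pu}, and it
induces a Morita equivalence between the Brauer correspondents of the two blocks
\cite{PZ}.

\begin{prop}\label{basic}
The equivalences that \eqref{equiv} induces between the blocks of the $k[L_i]$
and the blocks of $k[G]$ are basic.
\end{prop}

\begin{proof}
Embed $J_i$ in $G\times L_i$ by $g\mapsto(g,\bar g)$, and put $X=X_i\otimes k$.
The bimodules in question are indecomposable summands of
$\Ind_{J_i}^{G\times L_i}X$. Each of them therefore has a source which is a
summand of the restriction of $X$ to an $\ell$-subgroup of $J_i$. By Lemma
\ref{integral}, $\End_k(X)\simeq k[J_i^1]\be_i$ is a summand of $k[J_i^1]$, on
which $J_i$ acts by conjugation, permuting a basis. Over an $\ell$-group, a
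summand of a permutation module is a permutation module. So the restriction of
$X$ is an endopermutation module, and the same is true of its summands.
\end{proof}

\begin{coro}\label{broue}
In the linear case, every block of $k[G]$ with abelian defect groups is derived
equivalent to its Brauer correspondent.
\end{coro}

\begin{proof}
Chuang and Rouquier \cite[\S7.3]{CR} proved this for the blocks of
$\GL_m(\FF_Q)$ with $Q$ prime to $\ell$. It passes to direct products, hence to
the $L_i$. It passes from the $L_i$ to $G$ by Proposition \ref{basic} and the
results recalled before it.
\end{proof}

\section{Multiplicities}\label{SecMult}

In this section we identify the rings $R_i$. Theorem \ref{types} shows that $G$
has as many conjugacy classes as the $L_i$ together. We refine this equality by
applying the steps of Section \ref{SecTypes} to the centralizers of separable
subrings. The character $\chi$ cannot simply be restricted to such a centralizer,
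because the trace of $\Mat_m(\FF_Q)$ vanishes on scalars when $p$ divides $m$.
The idempotent $\varepsilon$ of 1.4 is used to correct this.

\subsection{Descent to centralizers}

Fix a semisimple ring $R$ and put $S=\widetilde R$. Let $(B,\fa,\chi)$ be a
triple, and let $\rho:S\to B$ be a homomorphism. For a $B$-bimodule $M$, we write
$M^\rho$ for $M^S$. Thus $B^\rho$ is the centralizer of $\rho(S)$ in $B$, and
$G(B^\rho)$ is the stabilizer of $\rho$ in $G(B)$.

The ring $\overline B{}^\rho$ is the endomorphism ring of a module over the
semisimple ring $R\otimes_{\FF_p}\overline B{}^{\rm op}$, so it is semisimple. By
(S1), it follows that
\begin{equation}\label{radrho}
\fr(B^\rho)=\fr(B)^\rho,\qquad \overline{B^\rho}=\overline B{}^\rho .
\end{equation}

Put $e=\rho(\varepsilon)$. The map $y\mapsto ey$ is additive and multiplicative
on $B^\rho$, and it commutes with $*$. The formula
\[
\chi_\rho(1+y)=\chi(1+ey),\qquad y\in\fa^\rho,
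\]
therefore defines a character of $1+\fa^\rho$, and $(B^\rho,\fa^\rho,\chi_\rho)$
is a triple. If $\fb$ is a layer for $(B,\fa,\chi)$, then $\fb^\rho$ is a layer
for this new triple, and $\fb^\rho/\fa^\rho=V^\rho$. Its pairing is
\begin{equation}\label{pairrho}
(x,y)\longmapsto\langle x,ey\rangle,\qquad x\in\fr(B)^\rho,\ y\in\fb^\rho .
\end{equation}
We put
\[
n_R(B,\fa,\chi)=\sum_{\rho\in\Hom(S,B)/G(B)}
\bigl|\Irr(G(B^\rho)|\chi_\rho)\bigr|,
\]
and we write $n_R(B)$ for $n_R(B,0,1)$.

\subsection{Compatibility with the construction}

\begin{prop}\label{compat}
Let $(B,\fa,\chi)$ be a triple.
\begin{enumerate}
\item If $\fa=\fr(B)$, then $n_R(B,\fa,\chi)=n_R(\overline B)$.
\item If $\fb$ is an isotropic layer, then
$n_R(B,\fa,\chi)=\sum_{\psi\in\Omega/G(B)}n_R(B_\psi,\fb,\psi)$.
\item If $\fb$ is a non-degenerate layer with complement $C$, then
$n_R(B,\fa,\chi)=n_R(C,\fa,\chi)$.
\end{enumerate}
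\end{prop}

\begin{proof}
(1) By \eqref{radrho} and Proposition \ref{terminal}, the set
$\Irr(G(B^\rho)|\chi_\rho)$ has as many elements as
$\Irr(G(\overline B{}^\rho))$. Sum over $\rho$ and use Lemma \ref{lift}.

(2) Fix $\rho$. The layer $\fb^\rho$ is isotropic by \eqref{pairrho}. Let
$\Omega_\rho$ be the set of $\tau$-invariant extensions of $\chi_\rho$ to
$1+\fb^\rho$, and let $\Omega(\rho)$ be the set of $\psi\in\Omega$ such that
$\rho(S)\subseteq B_\psi$. For any extension $\psi$ of $\chi$ to $1+\fb$, put
$\psi_\rho(1+y)=\psi(1+ey)$ for $y\in\fb^\rho$.

\begin{lemm}\label{bij}
The map $\psi\mapsto\psi_\rho$ is a $G(B^\rho)$-equivariant bijection from
$\Omega(\rho)$ to $\Omega_\rho$.
\end{lemm}

\begin{proof}
Let $\mathcal E$ be the set of all extensions $\psi$ of $\chi$ to $1+\fb$,
invariant under $\tau$ or not, such that $d_\psi\circ\rho=0$. For any extension
$\psi$, the derivation $d_\psi\circ\rho$ is inner by (S2). By the first formula
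of \eqref{twist}, $\mathcal E$ is thus non-empty, and it is a torsor under
$(V^\vee)^\rho$.

The set $\mathcal E'$ of all extensions of $\chi_\rho$ to $1+\fb^\rho$ is a
torsor under $(V^\rho)^\vee$. The map $\psi\mapsto\psi_\rho$ from $\mathcal E$ to
$\mathcal E'$ is compatible with the isomorphism
$(V^\vee)^\rho\to(V^\rho)^\vee$ of Lemma \ref{dual}. It is therefore bijective.

The set $\mathcal E$ is stable under $\tau$ by the second formula of
\eqref{twist}. Our bijection commutes with $\tau$ and with $G(B^\rho)$, because
$e^*=e$ and $e$ commutes with $B^\rho$. The lemma follows on taking the fixed
points of $\tau$.
\end{proof}

For $\psi\in\Omega(\rho)$, the stabilizer of $\psi_\rho$ in $G(B^\rho)$ is thus
$G(B^\rho)\cap G(B_\psi)=G(B_\psi^\rho)$. Proposition \ref{iso}, applied to
$B^\rho$, gives
\[
\bigl|\Irr(G(B^\rho)|\chi_\rho)\bigr|
=\sum_{\psi\in\Omega(\rho)/G(B^\rho)}\bigl|\Irr(G(B_\psi^\rho)|\psi_\rho)\bigr| .
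\]
Hence $n_R(B,\fa,\chi)$ is the sum of the numbers
$|\Irr(G(B_\psi^\rho)|\psi_\rho)|$ over the $G(B)$-orbits of pairs $(\rho,\psi)$
with $\psi\in\Omega$ and $\rho(S)\subseteq B_\psi$. Grouping these orbits
according to the orbit of $\psi$ gives (2).

(3) Since $\overline C=\overline B$, Lemma \ref{lift} shows that
$\Hom(S,C)/G(C)\to\Hom(S,B)/G(B)$ is bijective. Let $\rho\in\Hom(S,C)$. The map
$x\mapsto\langle x,\cdot\rangle$ is an isomorphism of bimodules $V\to V^\vee$, so
it maps $V^\rho$ onto $(V^\vee)^\rho$. By Lemma \ref{dual} and \eqref{pairrho},
the layer $\fb^\rho$ is non-degenerate.

Apply (S1) to the exact sequence $0\to\fa\to C\oplus\fb\to B\to0$. This gives
$C^\rho+\fb^\rho=B^\rho$ and $C^\rho\cap\fb^\rho=\fa^\rho$. By \eqref{radrho} and
\eqref{pairrho}, $\fr(C^\rho)$ pairs trivially with $\fb^\rho$. Thus $C^\rho$ is
a complement to $\fb^\rho$. By Proposition \ref{heis}, the sets
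$\Irr(G(C^\rho)|\chi_\rho)$ and $\Irr(G(B^\rho)|\chi_\rho)$ have the same number
of elements, which gives (3).
\end{proof}

Following the induction in the proof of Theorem \ref{types}, we obtain the next
statement.

\begin{coro}\label{count}
For every semisimple ring $R$, we have $n_R(A)=\sum_in_R(R_i)$.
\end{coro}

\subsection{Proof of Theorem \ref{ThB}}

For semisimple rings $R$ and $R'$, let $h_R(R')$ be the number of
$G(R')$-conjugacy classes of homomorphisms $R\to R'$. Extend $h_R$ to a linear
form on $\Mm$. The following is the counting argument of Lov\'asz \cite{Lo}.

\begin{lemm}\label{lovasz}
An element $\xi\in\Mm$ killed by all the $h_R$ is zero.
\end{lemm}

\begin{proof}
Define $h'_R$ in the same way, counting injective homomorphisms only. Then
$h_R=\sum_{\fa}h'_{R/\fa}$, where $\fa$ runs over the ideals of $R$. By induction
on $|R|$, all the $h'_R$ kill $\xi$. If $\xi\neq0$, choose $R$ of maximal
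cardinality among the rings that occur in $\xi$. It embeds in itself and in no
other ring occurring in $\xi$. So $h'_R(\xi)\neq0$, a contradiction.
\end{proof}

Let $B$ be any ring. A finite group has as many irreducible representations as
conjugacy classes. So $n_R(B)$ is the number of $G(B)$-orbits of pairs
$(\rho,g)$, where $\rho\in\Hom(\widetilde R,B)$ and $g\in G(B)$ commutes with the
image of $\rho$. Counting these orbits according to the class of $g$ and using
Lemma \ref{lift}, we find
\[
n_R(B)=\sum_g\bigl|\Hom(\widetilde R,B^g)/G(B^g)\bigr|=h_R(\Phi(B)).
\]
Corollary \ref{count} and Lemma \ref{lovasz} now give
$\Phi(A)=\sum_i\Phi(R_i)$.

It remains to prove uniqueness. For semisimple $R$, let $z(R)\geqslant1$ be the
number of elements of $G(R)$ that are central in $R$. Then $\Phi(R)-z(R)[R]$ is a
sum of classes of rings of cardinality less than $|R|$. The endomorphism
$[R]\mapsto\Phi(R)$ of $\Mm$, which we also denote by $\Phi$, is therefore
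triangular with non-zero diagonal. It is thus injective, and Theorem \ref{ThB} is
proved. \qed

\subsection{General linear groups}

We now prove Theorem \ref{ThC}, so we are in the linear case. With the product
$[R][R']=[R\times R']$, and the zero ring as unit, $\Mm\otimes\QQ$ is a
polynomial algebra on the classes of simple rings. The map $\Phi$ is an injective
endomorphism of this algebra. We let it act coefficientwise on power series in
$t$, and we put
\[
E_f(t)=\sum_{m\geqslant0}[\Mat_m(\FF_{q^f})]\,t^m .
\]

A conjugacy class of $\GL_n(\fo)$ is an isomorphism class of
$\fo[X,X^{-1}]$-modules that are free of rank $n$ over $\fo$. Direct summands of
such a module are again free over $\fo$. Suppose that the module is the sum of
$m_k$ copies of pairwise non-isomorphic indecomposable modules whose endomorphism
rings have residue fields $\FF_{q^{f_k}}$. Then its own endomorphism ring has
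semisimple quotient $\prod_k\Mat_{m_k}(\FF_{q^{f_k}})$. By the Krull--Schmidt
theorem,
\begin{equation}\label{euler}
\sum_{n\geqslant0}\Phi(\Mat_n(\fo))\,t^n=\prod_{d,f}E_f(t^d)^{a(d,f)}.
\end{equation}
The same formula for the field $\FF_{q^\varphi}$ in place of $\fo$ reads
\begin{equation}\label{eulerfield}
\Phi(E_\varphi(t))=\prod_{j\geqslant1}\prod_{e\geqslant1}
E_{\varphi j}(t^{ej})^{\nu(q^\varphi,j)} .
\end{equation}

In \eqref{defc}, the coefficient of $c(d,f)$ is $q^f-1$, and all other terms have
$\delta<d$. So \eqref{defc} defines rational numbers $c(d,f)$. For an
indecomposable $g\in\GL_d(\fo)$, the space $\FF_q^d$ is a module over the
centralizer of $g$. Hence $a(d,f)=0$ unless $f$ divides $d$, and by induction the
same holds for $c(d,f)$. The product
\[
F(t)=\prod_{\delta,\varphi}E_\varphi(t^\delta)^{c(\delta,\varphi)}
\]
is thus a well defined power series. By \eqref{defc} and \eqref{eulerfield}, its
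image under $\Phi$ is the right-hand side of \eqref{euler}.

By Theorem \ref{ThB} and the injectivity of $\Phi$, the coefficient of $t^n$ in
$F(t)$ is the sum $\sum_i[R_i]$ attached to $A=\Mat_n(\fo)$. In particular
$c(d,f)$, which is the coefficient of $[\FF_{q^f}]t^d$ in $F(t)$, is a
non-negative integer. We may therefore write
$F(t)=\prod_{x\in\Xx}E_{f(x)}(t^{d(x)})$. Expanding this product gives Theorem
\ref{ThC}. \qed

\begin{exem}
Take $\fo=\Oo_r$ and $n=2$, and let $\varpi$ be a uniformizer. A non-scalar
matrix has the form $\alpha+\varpi^j\beta$, where $0\leqslant j<r$, the scalar
$\alpha$ lies in a fixed set of representatives modulo $\varpi^j$, and
$\beta\in\Mat_2(\Oo_{r-j})$ is non-scalar modulo $\varpi$. Its class is given by
$j$, $\alpha$ and the characteristic polynomial of $\beta$ (see \cite{AOPV}). It
is indecomposable with $f=1$ if this polynomial has a double root modulo
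$\varpi$, and with $f=2$ if it is irreducible modulo $\varpi$. Writing
$Q=q^{r-1}$, we obtain from \eqref{defc}
\[
c(1,1)=Q,\qquad c(2,1)=\frac{qQ(Q-1)}{q-1},\qquad c(2,2)=\frac{Q(Q-1)}2 .
\]
For $\GL_2(\Oo_r)$, the list of the groups $G(R_i)$ thus consists of $Q$ copies
of $\GL_2(\FF_q)$, of $Q(Q-1)/2$ copies each of $\FF_q^\times\times\FF_q^\times$
and of $\FF_{q^2}^\times$, and of $c(2,1)$ copies of $\FF_q^\times$.
\end{exem}

\end{document}
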